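\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\begin{document}
\title{Finite-Time Singularities of the Ricci Flow for Pinched Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Hamilton's Ricci flow \cite{H} deforms a Riemannian metric on a closed $n$-manifold by the equation
\begin{equation}\label{RF}
\partial_t g=-2\Ric ,
\end{equation}
in the hope that, after rescaling, the metric will approach an Einstein metric. This happens when the initial sectional curvatures are close enough to $+1$, with a pinching constant that depends on $n$ alone (see \cite{Hu}). For curvatures close to $-1$, Ye \cite{Y} proved convergence with a pinching constant that also involves the diameter or the volume.

Farrell and Ontaneda \cite{FO1} found, for every $n>10$, closed hyperbolic $n$-manifolds with arbitrarily well pinched metrics whose flow does not converge to a negatively curved Einstein metric. Their argument is topological and does not tell what the flow does instead. As their Corollary 4 makes explicit, it leaves room for convergence to an unstable Einstein metric. So does their later theorem \cite{FO2} that the space of negatively curved metrics is disconnected for $n\ge 10$. In particular, neither result excludes that the flow from a negatively curved metric always exists for all time. Ma and Xu \cite{MX} record this statement as a conjecture of Hamilton. Positive results for rotationally symmetric metrics are in \cite{MX}, \cite{BW}.

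The purpose of this note is to show that long-time existence fails in every dimension $n\ge5$, however good the pinching, and that it fails on an open set of metrics.

{\it Definition.} A metric is {\it $\epsilon$-pinched} if its sectional curvatures lie in $[-1-\epsilon,-1+\epsilon]$. It is {\it immortal} if the solution of (\ref{RF}) starting at it exists for all $t\ge0$.

{\bf Theorem.} {\it For every $n\ge5$ and $\epsilon>0$ there is $r_0>0$ with the following property. If a closed hyperbolic $n$-manifold $(N,h_0)$ contains an embedded ball of radius $r_0$, then $N$ carries a metric $h$ such that

(i) $h$ is $\epsilon$-pinched, and is joined to $h_0$ by a smooth path of $\epsilon$-pinched metrics, all equal to $h_0$ outside the ball;

(ii) the Ricci flow starting at $h$, or at any metric sufficiently $C^\infty$-close to $h$, becomes singular in finite time.}

By residual finiteness, every closed hyperbolic manifold has a finite cover containing such a ball. Dimensions $3$ and $4$ are not settled here.

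We shall distort hyperbolic space slowly as one moves away from a totally geodesic $H^{n-2}$. Slow warping is the device of Gromov--Thurston \cite{GT} and Farrell--Jones \cite{FJ}. The flow carries the distortion inward, where it accumulates. For a long time the solution follows the black hole Einstein metrics used by Anderson \cite{An} and Fine--Premoselli \cite{FP}, and a neck forms in $H^{n-2}$. Near the neck the flow is then modeled on a symmetric flow on $\R^2\times\R\times S^{n-3}$, in which the sphere pinches. (Headrick and Wiseman \cite{HW} observed a similar pinching of a horizon numerically.) A degree argument shows that the flow on $N$, which need not have any symmetry, cannot survive this. Other borrowed ideas are credited where they occur.

{\bf Proof.} Put $m=n-1$ and $p=n-3\ge2$. We write $R$ for scalar curvature and $\Box=\partial_t-\Delta$. {\it Bounded geometry} means completeness, bounds on the curvature and on each of its derivatives, and a positive lower bound on the injectivity radius. All solutions are complete, with bounded curvature on compact time intervals. In this class we have Shi's existence theorem and derivative estimates \cite{Sh}, and uniqueness \cite{CZ}; in particular isometries persist. We also use the equation
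\begin{equation}\label{NRF}
\partial_t g=-2\Ric-2mg ,
\end{equation}
which becomes (\ref{RF}) on multiplying $g$ by $e^{2mt}$ and taking $(e^{2mt}-1)/2m$ as time. We begin with two general facts. The first is standard.

{\bf Claim 1.} {\it Let $g(t)$, $0\le t\le T$, solve (\ref{RF}) on $M$, with $g(0)$ of bounded geometry. Let $g_j(t)$, $0\le t\le T_j\le T$, be solutions on manifolds $M_j$. Suppose that $\iota_j^*g_j(0)\to g(0)$ smoothly on compact sets, for embeddings $\iota_j$ of an exhaustion of $M$. Then $\iota_j^*g_j(t)-g(t)\to0$ smoothly on compact sets, uniformly for $t\in[0,T_j]$. The same holds for (\ref{NRF}).}

We use Perelman's pseudolocality theorem in the form of \cite[Theorem 1.2]{Lu}: given $v>0$ there is $\epsilon_0>0$ such that, if initially $|\Rm|\le\ell^{-2}$ on a ball of radius $\ell$ and volume at least $v\ell^n$, then $|\Rm|\le(\epsilon_0\ell)^{-2}$ at its center for $t\le(\epsilon_0\ell)^2$, as long as the solution exists. One choice of $\ell$ and $v$ serves, with room to spare, for all balls in all the $g(t)$. So on $[0,(\epsilon_0\ell)^2]$ the $\iota_j^*g_j$ eventually satisfy the same curvature bound on every compact set. By Shi's local estimates they subconverge to a complete solution of bounded curvature, which is $g$ by uniqueness. Finitely many repetitions give Claim 1.

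{\bf Claim 2.} {\it Let $g(t)$, $t_0\le t\le t_0+2n\ell^2$, solve (\ref{RF}) on a closed $n$-manifold $M$. Let $\Omega\subset M$ be a compact domain, and let $U:M\to S^3\subset\R^4$ be a smooth map with constant value $o$ off the interior of $\Omega$. Assume that $R\le 1/(8\ell^2)$ on $\partial\Omega$ at all times, and that at time $t_0$
$$|dU|^2\le\frac1{8n\ell^2}\ \text{ and }\ R\ge-\frac1{8\ell^2}\ \text{ on }M,\qquad R\ge\frac1{\ell^2}\ \text{ where }U\neq o.$$
Then $U^*:H^3(S^3,o)\to H^3(\Omega,\partial\Omega)$ is zero.}

We may take $t_0=0$ and $\ell=1$. Evolve $U$, as a map to $\R^4$, by $\Box U=0$. Since $\Box|dU|^2=-2|\nabla dU|^2$, the bound on $|dU|$ persists. Since $\Box|U|^2=-2|dU|^2$, we get $|U|^2\ge1/2$ for $t\le 2n$.

Put $\varphi=\frac38-\frac12\langle U,o\rangle$. Then $\Box\varphi=0$, and $R\ge\varphi$ at $t=0$. As $\Box R\ge\frac2nR^2$, we have $R\ge\varphi$ at all times, so $\varphi\le1/8$ on $\partial\Omega$. Moreover, while $2t\max\varphi<n$, the function $F=\varphi/(1-2t\varphi/n)$ is convex in $\varphi$ and so satisfies $\Box F\le\frac2nF^2$. Hence $R\ge F$. Since $R$ is finite, $2t\max\varphi$ never reaches $n$, and $\varphi<1/4$ at $t=2n$. (This is a form of Bamler's bound for heat kernel averages of $R$ in \cite{Ba}.)

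Thus the homotopy $U/|U|$ keeps $\partial\Omega$ in the open hemisphere centered at $o$, and ends with all of $\Omega$ in that hemisphere. Claim 2 follows.
\vspace{.2in}

We now define the initial metrics. Use polar coordinates on both factors of $\R^n=\R^2\times\R^{p+1}$, with radii $x$ and $z$. The hyperbolic metric is
$$dx^2+\sinh^2x\,d\theta^2+\cosh^2x\,(dz^2+\sinh^2z\,g_{S^p}).$$
Fix a smooth $\sigma_0:\R\to[-1,1]$ equal to $1$ outside $(1,3)$, with $\sigma_0(2)=-1$. For large $Z$ put $\sigma(z)=\sigma_0(z/Z)$ and
$$\gamma_\tau=e^{2\tau}dz^2+e^{2\tau\sigma(z)}\sinh^2z\,g_{S^p}.$$
For small $\delta>0$ put
$$(q_1,\dots,q_m)=(1,\,1+\delta,\,1+\delta\sigma,\dots,1+\delta\sigma),\qquad \lambda=\Big(\frac1m\sum q_i^2\Big)^{1/2},$$
and $\nu=1+(\lambda-1)\tanh^2x$. Our metric is
$$g_Z=\nu^2dx^2+\sinh^2x\,d\theta^2+\cosh^2x\,\gamma_{\delta\log\cosh x}.$$

{\bf Claim 3.} {\it Let $\delta$ be small in terms of $n$ and $\epsilon$, and let $Z,L\ge2$. Then there is a smooth path of $\epsilon$-pinched metrics on $\R^n$, all equal to the hyperbolic metric outside $\{x,z\le2L\}$, from the hyperbolic metric to one that equals $g_Z$ on $\{x,z\le L\}$.}

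Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0\le\mu\le1$ consider
$$e^{2f_0}dx^2+\sinh^2x\,d\theta^2+\cosh^2x\,(e^{2f_1}dz^2+e^{2f_2}\sinh^2z\,g_{S^p}),$$
$$(f_0,f_1,f_2)=\mu\,\chi(x/L)\chi(z/L)\,(\log\nu,\ \delta\log\cosh x,\ \delta\sigma\log\cosh x).$$
Uniformly in $\mu,Z,L$, the function $f_0$ is $O(\delta)$ in $C^2$, and the first two $x$-derivatives of $f_1,f_2$ are $O(\delta)$. The functions $f_1,f_2$ and their other derivatives of order at most two are $O(\delta(1+x))$.

On $\{x\le2\}$ the metric is therefore $O(\delta)$-close in $C^2$ to the hyperbolic one. (For $z\le2$ the functions $f_0$ and $f_1=f_2$ depend only on $x$, and $f_0$ is even in $x$ and vanishes at $0$.) On $\{x\ge1\}$ use the curvature formulas for warped products, with fiber $H^{n-2}$ where $z\le2$. In an orthonormal frame, a term containing a $z$-derivative or the curvature of a fiber carries a factor $e^{-f_i}/\cosh x\le2e^{-x/2}$, with $i=1$ or $2$. This factor absorbs the powers of $1+x$. The other terms involve only $f_0$ and $x$-derivatives of the $f_i$. Hence each term differs by $O(\delta)$ from its value at $\mu=0$, which gives Claim 3.
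\vspace{.2in}

To follow the flow of $g_Z$ we need a family of Einstein metrics. For $0\le\kappa\le1$ and $r\ge1$ put
$$V=r^2-\kappa-(1-\kappa)r^{3-n},\qquad \beta=\frac2{V'(1)},\qquad k=\kappa\beta^2,\qquad w=(1-\kappa)r^{1-n}.$$
Then $0\le w\le1$, and $\kappa\mapsto k$ is a diffeomorphism of $[0,1]$. If $\gamma$ is an $(n-2)$-dimensional metric of constant curvature $-k$, then
$$G_k=V^{-1}dr^2+\beta^2V\,d\theta^2+\beta^2r^2\gamma$$
is smooth at $r=1$. Its curvature operator is diagonal. The $(r,\theta)$-plane, the mixed planes and the planes tangent to the last factor have curvatures
$$-1+\tfrac{(n-2)(n-3)}2\,w,\qquad -1-\tfrac{n-3}2\,w,\qquad -1+w .$$
Hence $\Ric=-mG_k$. Defining $x$ by $\sinh^2x=\beta^2V$, we get
$$G_k=F_k^2dx^2+\sinh^2x\,d\theta^2+P_k^2\cosh^2x\,\gamma,\qquad F_k=\frac{2\cosh x}{\beta V'},\quad P_k=\frac{\beta r}{\cosh x}.$$
Here $F_1=P_1=1$ and $F_k(0)=1$. The functions $F_k-1$ and $P_k-1$ are even in $x$, and are $O(e^{-2x})$ with all derivatives in $(k,x)$.

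Let $\mathring R$ denote the action of the curvature on symmetric 2-tensors, with the sign for which $\mathring Rg=\Ric$. For $G_k$ its eigenvalues are $-m$, the negatives of the three curvatures above, and $1+\frac12n(n-3)w$. The last belongs to ${\rm diag}(n-2,n-2,-2,\dots,-2)$ and is the largest.

{\bf Claim 4.} {\it There is $C_0=C_0(n)>0$ such that, on every $G_k$, the function $\omega=r^{-3/4}+C_0r^{3/4-m}$ satisfies}
$$\big(-\Delta-2-n(n-3)w\big)\,\omega\ge\omega/3 .$$

On functions of $r$ we have $\Delta=r^{2-n}\partial_r\,r^{n-2}V\partial_r$. So the operator in the claim multiplies $r^{-\alpha}$ by
$$\alpha(m-\alpha)-2+\alpha(\alpha+3-n)\kappa r^{-2}+\big(\alpha^2-n(n-3)\big)w .$$
For both exponents $\alpha(m-\alpha)-2\ge7/16$, because $m\ge4$. For $\alpha=3/4$ the expression therefore exceeds $1/3$ when $r$ is large. For $\alpha=m-3/4$ the term with $\kappa$ is nonnegative, and the rest is affine in $w$ and equals $m/4$ at $w=1$. So in this case the expression is at least $7/16$ everywhere. Any large $C_0$ gives Claim 4.

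Our approximate solution, which starts at $g_Z$, is
\begin{equation}\label{bar}
\bar g(t)=\nu^2F_k^2dx^2+\sinh^2x\,d\theta^2+P_k^2\cosh^2x\,\gamma_\tau ,
\end{equation}
where $k=e^{-2\delta mt}$ and $\tau=\delta(mt+\log\cosh x)$. We regard $\omega$ as a function of $(x,t)$ through $k$. It is comparable to $e^{-3x/4}$, and its derivatives are $O(\omega)$.

Given a large number $\rho$, take $Z$ with $\sinh(Z/2)>\rho$. Let $t_Z$ be the first time at which
$$\min_{z\ge Z}\,e^{\delta mt\sigma(z)}\sinh z=\rho ,$$
and let $z_Z\in(Z,3Z)$ attain this minimum. Then
$$\log(\rho^{-1}\sinh Z)\le\delta mt_Z\le\log(\rho^{-1}\sinh2Z).$$
So, for fixed $\delta$ and $\rho$, we have $t_Z\to\infty$ and $\limsup\sigma(z_Z)\le-1/2$ as $Z\to\infty$.

Put $Y=(m-\lambda^{-2}\sum q_i)\tanh x\,\partial_x$ and
$$E=\partial_t\bar g+2\Ric(\bar g)+2m\bar g-{\cal L}_Y\bar g .$$
Let $Y'$ be DeTurck's vector field $g^{ij}(\Gamma_{ij}^l-\bar\Gamma_{ij}^l)\partial_l$. For $g=\bar g+\xi$, the equation $\partial_tg=-2\Ric-2mg+{\cal L}_{Y+Y'}g$ takes the form
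\begin{equation}\label{DT}
(\partial_t-\Delta-\nabla_Y-{\cal A})\,\xi=Q(\xi)-E .
\end{equation}
Here the operators are those of $\bar g$,
$${\cal A}\xi=2\mathring R\xi+(\Ric+m\bar g)*\xi+\nabla Y*\xi ,$$
and $Q$ is a smooth function of $(\xi,\nabla\xi,\nabla^2\xi)$ vanishing to second order at $0$. A solution of (\ref{DT}) gives one of (\ref{NRF}) after pulling back by diffeomorphisms. Let $\Lambda$ be the pointwise maximum of $\langle{\cal A}\xi,\xi\rangle$ over $|\xi|=1$.

{\bf Claim 5.} {\it For $\delta$ small, $\rho$ large and $0\le t\le t_Z$, the metrics $\bar g(t)$ have bounded geometry, and $\partial_t\bar g$ and $Y$ are bounded with all derivatives, uniformly in $\delta,\rho,Z,t$. For each $i$, the space-time derivatives of $E$ of order at most $i$ are $o(1)\,\omega$, uniformly as $\delta\to0$ and $\rho\to\infty$. Moreover}
\begin{equation}\label{barrier}
(\partial_t-\Delta-Y-\Lambda)\,\omega\ge\omega/4 .
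\end{equation}

We work in charts of unit size about a point $(x_0,z_0,t_0)$, where $\tau=\tau_0$. Estimates include any fixed number of derivatives. Let $\gamma'=\cosh^2x_0\,\gamma_{\tau_0}$. On $\{z\le Z\}$ this metric has constant curvature $-e^{-2\tau_0}/\cosh^2x_0$, and we use normal coordinates. On $\{z\ge Z/2\}$ write $\gamma'=d\zeta^2+e^{2\psi}g_{S^p}$, and use $\zeta$ together with rescaled normal coordinates on the sphere. There, since $t_0\le t_Z$,
\begin{equation}\label{psi}
e^{\psi}\ge\rho\,(\cosh x_0)^{1-\delta},\qquad
\partial_\zeta=\frac{e^{-\tau_0}}{\cosh x_0}\,\partial_z,\qquad
\psi_\zeta=\frac{e^{-\tau_0}(\coth z+\tau_0\sigma')}{\cosh x_0}.
\end{equation}
The derivatives of $\sigma$ are $O(1/Z)$ and $\tau_0e^{-\tau_0}\le1$. So in either chart $\gamma'$ is Euclidean, and $\sigma$ is constant, up to $O(e^{-x_0})$. Passing from $\tau_0$ to $\tau$ multiplies the two parts of $\gamma'$ by $e^{2(\tau-\tau_0)}$ and $e^{2(\tau-\tau_0)\sigma}$, and $\tau-\tau_0=O(\delta)$ in the chart.

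It follows that for $x_0\ge2$, after a linear change of coordinates, $\bar g$ is within $O(e^{-x_0})$ of
\begin{equation}\label{sol}
\hat g=\lambda^2dx^2+\sum_{i=1}^m e^{2q_ix+2m(q_i-1)t}\,d\theta_i^2 ,
\end{equation}
with $q_i$ and $\lambda$ frozen at $z_0$. This is a homogeneous expanding soliton on $\R^n$, of a well-known kind \cite{La}. Its Ricci eigenvalues are $-m$ and $-\lambda^{-2}q_i\sum q_j$. Hence it satisfies exactly
$$\partial_t\hat g=-2\Ric-2m\hat g+{\cal L}_{\hat Y}\hat g,\qquad \hat Y=\big(m-\lambda^{-2}\textstyle\sum q_j\big)\partial_x .$$
Therefore $E=O(e^{-x})$ and $\Lambda=2+O(\delta)+O(e^{-x})$ for $x\ge2$.

On a fixed bounded range of $x$, use the charts for $\gamma'$ with $x_0=0$, and put $k=k(t_0)$. By (\ref{psi}), either $\gamma'$ has constant curvature $-k$, or it is within $O(Z^{-1}+\rho^{-2})$ of the metric $d\zeta^2+e^{2\sqrt k\zeta}g_{\R^p}$, which does. So $\bar g$ is within $o(1)$ of the static metric $G_k$, while $Y=O(\delta)$. Thus $E=o(1)$ and $\Lambda=2+n(n-3)w+o(1)$ on this range.

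The two descriptions give the bounds on the geometry. They also give the estimate for $E$, since $e^{-x}/\omega\to0$ as $x\to\infty$, and they show that $\Lambda=2+n(n-3)w+o(1)$ uniformly. Finally, $\omega$ depends only on $x$ and $k$, so by (\ref{bar}) the function $(\partial_t-\Delta-Y)\omega$ differs from $-\Delta_{G_k}\omega$ by $O(\delta)\omega$. Claim 4 now gives (\ref{barrier}), and Claim 5 is established.

Let $\|\cdot\|_0$ and $\|\cdot\|_2$ be the suprema, over parabolic cylinders of unit size, of $\omega^{-1}$ times the parabolic H\"older norms of orders $\frac12$ and $2+\frac12$.

{\bf Claim 6.} {\it Let $\eta>0$ be small in terms of $n$. If $\delta$ is small and $\rho$ is large, then (\ref{DT}) has a unique solution on $[0,t_Z]$ with $\xi(0)=0$ and $\|\xi\|_2\le\eta$. The same holds, with no initial condition, for any background defined for $t\le0$, or for $t\in\R$, that satisfies the same bounds as in Claim 5.}

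Consider the linear equation $(\partial_t-\Delta-\nabla_Y-{\cal A})\xi=\Theta$. In the weak sense $(\partial_t-\Delta-Y-\Lambda)|\xi|\le|\Theta|$. By (\ref{barrier}) and the maximum principle, a bounded solution starting at time $t'$ satisfies
$$|\xi|/\omega\le4\sup(|\Theta|/\omega)+e^{-(t-t')/4}\sup_{t=t'}(|\xi|/\omega).$$
With the local Schauder estimates, this gives $\|\xi\|_2\le C\|\Theta\|_0$ for zero initial data, where $C$ depends only on $n$. Letting $t'\to-\infty$ gives existence, uniqueness and the same estimate on the infinite intervals. As $\omega$ is bounded,
$$\|Q(\xi)-Q(\xi')\|_0\le C\eta\,\|\xi-\xi'\|_2$$
on the ball of radius $\eta$. Since $\|E\|_0$ is as small as we please, Claim 6 follows from the contraction principle.

By interior estimates, every derivative of $\xi$ is $O(\omega)$ for $t\ge1$. Put
$$g_Z'=\bar g(t_Z)+\xi(t_Z).$$
This metric is isometric to the time $t_Z$ metric of the solution of (\ref{NRF}) starting at $g_Z$. Put also
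$$\Omega_Z=\{x\le Z,\ Z/2\le z\le4Z\}\cong D^3\times S^p,\qquad X=\R^2\times\R\times S^p.$$
We fix $\eta$, and then $\delta$ and $\rho$, so that Claims 3, 5 and 6 apply and the smallness conditions in the next proof hold. Then we let $Z\to\infty$.

{\bf Claim 7.} {\it Use the coordinate $\zeta=e^{\delta mt_Z}(z-z_Z)$ in place of $z$. Along a subsequence, $g'_Z$ converges smoothly on compact subsets of $X$ to a metric of bounded geometry
\begin{equation}\label{form}
g_*=ds^2+a(s)^2d\theta^2+c(s)^2d\zeta^2+b(s)^2g_{S^p},
\end{equation}
where $s=s(x)$ is the distance from the axis $\{x=0\}$, such that:

(a) $b_s\ge0$ and $0\le a_s\le\sqrt{K^2+ma^2}$ for some $K>1$;

(b) $a\to\infty$ as $s\to\infty$, and $b\le C(1+a)^\vartheta$ with $\vartheta=1-\delta/2$;

(c) along any sequence of base points with $x\to\infty$, $g_*$ subconverges to an immortal metric of bounded geometry.

\noindent Also, along any sequence of base points in $\partial\Omega_Z$, $g'_Z$ subconverges to an immortal metric of bounded geometry.}

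Shift time by $t_Z$, and assume $\sigma(z_Z)\to\sigma_*\in[-1,-1/2]$. Then $\bar g$ converges to the background on $X\times(-\infty,0]$ given by (\ref{bar}) with $k=0$, $\sigma=\sigma_*$ and
$$\gamma_\tau=e^{2\tau}d\zeta^2+\rho^2e^{2\sigma_*\tau}g_{S^p}.$$
The bounds of Claim 5 pass to the limit, and $\xi$ subconverges to the solution that Claim 6 provides for this background. By uniqueness, that solution is invariant under $O(2)\times{\rm Isom}(\R)\times O(p+1)$. This gives (\ref{form}).

At time $0$ the background has $\bar a=\sinh x$ and $\bar b=\rho\beta r(\cosh x)^{\delta\sigma_*}$, so
$$\partial_x\log\bar a=\coth x,\qquad \partial_x\log\bar b=(F_0/P_0+\delta\sigma_*)\tanh x .$$
The functions $\log(a/\bar a)$ and $\log(b/\bar b)$ are even in $x$ and $O(\eta)$ in $C^2$. Hence their derivatives are $O(\eta\tanh x)$, and $a_s,b_s\ge0$ if $\eta$ and $\delta$ are small in terms of $n$. The rest of (a) holds because $a_s/a\to1/\lambda<\sqrt m$ at infinity. Property (b) follows from the formulas for $\bar a$ and $\bar b$.

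If $x\to\infty$ along the base points, then $\xi\to0$ near them, and the limit is one of the immortal metrics (\ref{sol}). This gives (c) and one case of the last assertion. In the other case $x$ is bounded, so $z=Z/2$ or $4Z$. Then the backgrounds converge to (\ref{bar}) with $k=0$, $\sigma=1$ and $\gamma_\tau=e^{2\tau}g_{\R^{n-2}}$. This background satisfies the bounds of Claim 5 for all real $t$, because a time translation acts on it as a dilation of $\R^{n-2}$. By uniqueness, the limit of $\xi$ is the restriction to $t\le0$ of the solution that Claim 6 provides on $\R$. So the limit metric is immortal, and Claim 7 holds.
\vspace{.2in}

We next study the flow $g(t)$ on $X$ starting at $g_*$. It keeps the form (\ref{form}), with $s$ now depending on $x$ and $t$. Time derivatives are taken at fixed $x$. Put
$$A=a_s/a,\qquad B=b_s/b,\qquad \Sigma=A^2+pB^2+(c_s/c)^2.$$
Under (\ref{NRF}),
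\begin{equation}\label{logs}
\Box\log a=\Box\log c=-m,\qquad \Box\log b=-m-(p-1)b^{-2},
\end{equation}
and any function $\varphi(x,t)$ satisfies
\begin{equation}\label{comm}
\Box(\varphi_s)=(\Box\varphi)_s+(m-\Sigma)\varphi_s .
\end{equation}

{\bf Claim 8.} {\it Under (\ref{NRF}) the inequalities (a) persist, and the solution becomes singular in finite time.}

Work first on a compact time interval. Since $-(A_s+A^2)$ and $-(B_s+B^2)$ are sectional curvatures, Riccati comparison bounds $B$, and bounds $A$ away from the axis. On the axis $B=0$, and near it $0<a_s<K$. By (\ref{comm}), $A$ and $B$ satisfy linear equations whose potentials are bounded above. So they remain nonnegative.

Let $\Psi=\sqrt{m+K^2a^{-2}}$, and let primes denote derivatives in $\log a$. Then $\Psi'=m/\Psi-\Psi$ and
$$\Box(A-\Psi)\le(m-A^2)A+m\Psi'+\Psi''A^2 .$$
The right side vanishes when $A=\Psi$, so away from the axis it is a bounded multiple of $A-\Psi$. Hence $A\le\Psi$ persists.

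Now put $S=\sqrt{K^2+ma^2}$ and $\Phi=\log(K+S)$. Then $\Phi'=1-K/S$ and $\Phi''=Kma^2/S^3$. As $A\le S/a$, we get $\Box\Phi=-m\Phi'-\Phi''A^2\ge-m$. Thus $\log b-\vartheta\Phi+(1-\vartheta)mt$ is a subsolution of the heat equation. It is bounded above on compact time intervals by (b), so
$$b\le Ce^{-(1-\vartheta)mt}(1+a)^\vartheta .$$

Suppose that the solution exists for all time, and let $\epsilon_1=e^{-6m}/(4K^2)$. At some time $t_1$ we have $b^2\le\epsilon_1(1+a^2)$. By (\ref{logs}) and (a),
$$\Box b^2\le-2,\qquad \Box a^2\ge-6ma^2-4K^2 .$$
So $\varphi=b^2-\epsilon_1e^{6m(t-t_1)}a^2$ satisfies $\Box\varphi\le-1$ on $[t_1,t_1+1]$, and tends to $-\infty$ at spatial infinity. Hence $\varphi\le\epsilon_1-1<0$ at time $t_1+1$. But $\varphi=b^2$ on the axis. This contradiction gives Claim 8.

From here on we use (\ref{RF}) on $X$, with maximal time $T<\infty$. The terms containing $m$ disappear from (\ref{logs}) and (\ref{comm}). By (c) and Claim 1, there is $x_1$ such that the curvature is bounded on $\{x\ge x_1\}\times[0,T)$. By Shi's estimates the metric is then smooth up to time $T$ on $\{x>x_1\}$. Let $D=\{x\le x_1+3\}$. On $D\times[0,T)$,
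\begin{equation}\label{grad}
a,\quad b,\quad a_s,\quad b_s,\quad |\log c|,\quad |(\log c)_s|\qquad\text{are bounded.}
\end{equation}
For the first three this follows from (a). For the others apply the maximum principle on $D$ to (\ref{logs}), (\ref{comm}) and their consequence
$$(\Box+2B\partial_s)\,b_s\le(p-1)b^{-2}(1-b_s^2)\,b_s ,$$
as in the neckpinch analysis of Angenent and Knopf \cite{AK}.

{\bf Claim 9.} {\it On $\{x\le x_1+2\}\times[T/2,T)$ we have $|\nabla^i\Rm|\le C_ib^{-2-i}$ for all $i\ge0$, and $a\ge C^{-1}\min(s,b)$.}

We use two results of Perelman \cite{P}; see \cite[Theorem 26.2 and Corollary 40.1]{KL}. A solution on a finite time interval with initial metric of bounded geometry is noncollapsed: a ball of radius $\ell$ at time $t$, on which $|\Rm|\le\ell^{-2}$ during $[t-\ell^2,t]$, has volume at least $\ell^n/C$. A nonflat ancient solution on a surface, of bounded curvature and noncollapsed at all scales, is compact.

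Suppose $b^2|\Rm|$ is unbounded on $D\times[0,T)$. Choose $(y_j,t_j)$ maximizing it over $D\times[0,t_j]$, with values tending to infinity. For large $j$ the point $y_j$ lies in $\{x<x_1\}$. Rescale so that $|\Rm|(y_j,t_j)=1$, and shift $t_j$ to $0$. Then $b_j=b(y_j,0)\to\infty$, and on $D$, for $t\le0$,
$$|\Rm|\le(b_j/b)^2,\qquad |\partial_t(b/b_j)^2|\le C(n).$$
By (\ref{grad}), $b/b_j\to1$ on bounded balls about $y_j$ at time $0$. If this convergence holds at one time, the displayed bounds control $b/b_j$ and the curvature on a preceding interval of fixed length. There $\nabla\log b$ and $\Box\log b$ tend to zero. So any limit of $\log(b/b_j)$ is a spatially constant weak solution of the heat equation, and hence is zero. By induction $b/b_j\to1$ at all $t\le0$. The same reasoning applies to $c$.

By noncollapsing and Hamilton's compactness theorem, the flows subconverge to the product of $\R^{p+1}$ with a nonflat ancient surface, of bounded curvature and noncollapsed at all scales. This surface is a limit of complete planes, so it is noncompact, a contradiction.

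Thus $|\Rm|\le Cb^{-2}$ and $|\partial_tb^2|\le C$ on $D$. With (\ref{grad}), this shows that $b$ varies by at most a factor $2$ on parabolic balls whose radius is a small fixed multiple of $b$. Shi's estimates give the derivative bounds. Finally, let $\ell$ be a small fixed multiple of $\min(s,b)$. Since $a$ is nondecreasing, a ball of radius $\ell$ centered at distance $s-\ell$ from the axis has volume at most $Ca(s)\ell^{n-1}$. Noncollapsing gives $a(s)\ge\ell/C$, which completes Claim 9.

{\bf Claim 10.} {\it The ratio $a/b$ is unbounded on $D\times[0,T)$.}

Suppose that $a\le Cb$ there. We extract a shrinking soliton satisfying the same inequality, and then show that none exists.

Divide $X$ by $\zeta\mapsto\zeta+1$; integrals are taken over the quotient. By Claim 9 there are times $t_1\to T$ at which the value $b_1$ of $b$ on the axis tends to $0$. Constants below do not depend on $t_1$. Now let $\tau=b_1^2+t_1-t$ and $\Box^*=-\partial_t-\Delta+R$. Let $u(x,t)>0$ solve $\Box^*u=0$ on $[0,t_1]$, with $\int u=1$ and with $u$ proportional to $\exp(-s^2/b_1^2)$ at time $t_1$. Write $u=\tau^{-(n-1)/2}e^{-f}$. By (\ref{grad}) and Claim 9, and since volume grows at most exponentially outside $D$,
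\begin{equation}\label{term}
f=s^2/b_1^2+O(1),\qquad \int s^2u\le Cb_1^2\qquad\text{at time }t_1 .
\end{equation}

We use Perelman's entropy with one dimension removed, in the manner of Lott \cite{Lo}. Put
$$v=\big(\tau(2\Delta f-|\nabla f|^2+R)+f\big)u,\qquad {\cal S}=\Ric+\nabla^2f-\frac{g}{2\tau},$$
and let ${\cal S}'$ be the restriction of ${\cal S}$ to the directions orthogonal to $\partial_\zeta$. Perelman's identity \cite[Proposition 9.1]{P} reads
$$\Box^*\big(v-\tfrac12u\log\tau\big)=-2\tau|{\cal S}|^2u .$$
The eigenvalue of ${\cal S}$ in the direction $\partial_\zeta$ is $-u^{-1}{\rm div}(u\nabla\log c)-1/(2\tau)$. Therefore
$$-\Box^*v\ge2\tau|{\cal S}'|^2u+2\,{\rm div}(u\nabla\log c).$$

Let $\chi(x)$ be a cutoff equal to $1$ for $x\le x_1+1$ and to $0$ for $x\ge x_1+2$. Near the support of $\nabla\chi$ the flow and the final values of $u$ are uniformly smooth, and $u$ has mass at most one. Local parabolic estimates bound $u$ in $C^2$ there. Since $u>0$, they also bound $|\nabla u|^2/u$. So $|v|\le C(1+|\log\tau|)$ there, and
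$$\frac d{dt}\int\chi v\ \ge\ 2\tau\int\chi|{\cal S}'|^2u-C(1+|\log\tau|).$$
The same local estimates give $\int\chi v\ge-C$ at $t=0$. At $t=t_1$, integration by parts, (\ref{term}) and Claim 9 give $\int\chi v\le C$. Also,
$$\frac d{dt}\int\chi u\log b=-(p-1)\int\chi b^{-2}u+O(1),$$
and $b\ge b_1$ at time $t_1$. Integrating both relations, we obtain
$$\int_0^{t_1}\!\tau\!\int\chi|{\cal S}'|^2u\,dt\le C,\qquad \int_0^{t_1}\!\!\int\chi b^{-2}u\,dt\le C+|\log b_1| .$$
The range $b_1^2\le\tau\le b_1$ has measure $|\log b_1|$ for $d\tau/\tau$. So it contains a time $t_2$ at which
\begin{equation}\label{good}
\tau^2\int\chi|{\cal S}'|^2u\le\frac{C}{|\log b_1|},\qquad \tau\int\chi b^{-2}u\le C .
\end{equation}

We next locate the mass of $u$ at time $t_2$. The function $\varphi=\chi b^2+1-\chi$ has $|\Box\varphi|\le C$, so (\ref{term}) gives $\int\varphi u\le C\tau$. Let $\psi$ solve the heat equation with $\psi=s$ at time $t_2$. Then $|\nabla\psi|\le1$, so $\int\psi u$ is constant and $\frac d{dt}\int\psi^2u\ge-2$. By (\ref{term}), the variance of $\psi$ with respect to $u$ is at most $Cb_1^2$ at time $t_1$. Hence the variance of $s$ at time $t_2$ is at most $C\tau$ (compare \cite{Ba}). By these bounds, (\ref{good}) and Chebyshev's inequality, at least half of the mass lies over an $s$-interval $J$ in $\{x\le x_1\}$, of length at most $C\sqrt\tau$, on which $C^{-1}\le b/\sqrt\tau\le C$.

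Rescale $g(t_2)$ by $1/\tau$, translate $s$ so that $0\in J$, and let $t_1\to T$. By (\ref{grad}), along a subsequence $a$ and $b$ converge locally uniformly and $c$ becomes constant. By Claim 9 the metrics converge smoothly where the limit of $b$ is positive. Discarding the $\zeta$-line, we obtain a manifold $X'$ with metric
$$g'=ds^2+a^2d\theta^2+b^2g_{S^p},\qquad s_-<s<\infty .$$
It satisfies $0<a\le Cb$ and $0\le a_s,b_s\le C$. It also has $R\ge0$, since $R$ was bounded below before rescaling. There are three possibilities:

(1) $s_-=-\infty$;

(2) $s_-$ is finite and $b\to0$ there;

(3) $s_-$ is a smooth axis, which we include in $X'$, and $b(s_-)>0$.

The functions $f$ converge too. For a compactly supported function $\phi$, integration by parts gives
$$\int\phi^2|\nabla f|^2e^{-f}\le\int\big(2\phi^2|\Delta f|+4|\nabla\phi|^2\big)e^{-f}.$$
So by (\ref{good}) the functions $e^{-f/2}$ are bounded in $H^1_{\rm loc}(X')$. They subconverge in $L^2_{\rm loc}$, and the limit is nonzero because of the mass over $J$. Since they depend only on $s$, they converge locally uniformly on $(s_-,\infty)$. Where the limit is positive, (\ref{good}) shows that the limit of $f$ satisfies
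$$\Ric+\nabla^2f=\tfrac12g'$$
weakly, hence smoothly. The equation $f_{ss}=\frac12-\Ric(\partial_s,\partial_s)$ prevents $f$ from tending to infinity at an interior point. Thus $f$ is finite, and the soliton equation holds, on all of $(s_-,\infty)$. On such a soliton $R+f_s^2-f$ is constant, so $f$ is bounded below.

Put $W=ab^pe^{-f}$. The $\theta\theta$ and $ss$ components of the soliton equation are
\begin{equation}\label{ode}
(WA)_s=-\tfrac12W,\qquad (\log W)_{ss}=-\tfrac12-A^2-pB^2 .
\end{equation}
So $WA=a_sb^pe^{-f}$ is nonnegative and strictly decreasing. Hence $a_sb^p$ has a positive lower bound near $s_-$. This is false in case (1), where $b$ is bounded and $a_s$ is integrable near $-\infty$. It is false in case (2), since $a_s$ is bounded.

In case (3) the curvature is bounded. (For $p=2$, complete solitons of this form are covered by the classification in \cite{IKMS}. We argue directly for all $p$.) Let $y=f_s/a$. If $e_\theta$ is the unit vector along $\partial_\theta$, then $y=(\frac12-\Ric(e_\theta,e_\theta))/a_s$ near the axis, so $y$ is smooth there. The soliton identity $\Delta\nabla f+\Ric(\nabla f)=0$ and (\ref{ode}) give
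$$(Wf_{ss})_s=\big(A^2+pB^2-\tfrac12\big)Wf_s,\qquad (Wa_s)_s=\big(A^2-\tfrac12\big)Wa .$$
Hence
$$(Wa^2y_s)_s=pB^2Wa^2y .$$
Multiply by $y$ and integrate. The boundary term vanishes at the axis. It vanishes at infinity because $ay_s=\Ric(e_\theta,e_\theta)-\Ric(\partial_s,\partial_s)$ is bounded, $ay=f_s=O(s)$, and $W$ has Gaussian decay by (\ref{ode}). Thus
$$\int Wa^2\,(y_s^2+pB^2y^2)\,ds=0 .$$
So $y$ is constant. It is not zero, because $f_s\ge-(\log W)_s\to\infty$. Therefore $b$ is constant, while $a=f_s/y$ is unbounded. This contradicts $a\le Cb$, and Claim 10 is proved.

{\bf Claim 11.} {\it There are $t_0\in[T/2,T)$ and arbitrarily small $\ell>0$ for which the following holds. Some smooth map $\R^2\times\R\to S^3$, equal to $o$ outside a compact set and of degree $\pm1$, defines a map $U:X\to S^3$ with $|dU|^2<1/(8n\ell^2)$ and $R>1/\ell^2$ at time $t_0$ on the closure of $\{U\ne o\}$.}

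Choose $t_j\to T$ such that the maximum of $a/b$ over $D$ at time $t_j$ tends to infinity. Let it be attained at $s_j$, where $a=a_j$, $b=\ell_j$ and $c=c_j$. By (\ref{grad}), $\ell_j\to0$ and $s_j/\ell_j\to\infty$. For each fixed $L$, on $[s_j-L\ell_j,s_j]$ we have
$$a/a_j\to1,\qquad c/c_j\to1,\qquad a/a_j\le b/\ell_j\le1 .$$
Take $(s-s_j)/\ell_j$, $a_j\theta/\ell_j$ and $c_j\zeta/\ell_j$ as coordinates. The period of the second tends to infinity. So $\ell_j^{-2}g(t_j)$ converges to the product of an open Euclidean half-space in $\R^3$ with the unit sphere $S^p$. The convergence is smooth by Claim 9, because $-a_{ss}/a$, $-b_{ss}/b$ and $-c_{ss}/c$ are sectional curvatures. The limit has $R=p(p-1)\ge2$. Choose a large ball in the half-space, and a degree one map to $S^3$ which collapses its complement to $o$ and has $|dU|^2<1/(8n)$. Taking $t_0=t_j$ and $\ell=\ell_j$, with $j$ large, gives Claim 11.
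\vspace{.2in}

We can now finish the proof. We assert that for some integers $Z$ and $L\ge 2$ the following holds.

$(*)$ {\it If a closed Riemannian $n$-manifold contains a copy of $\{x,z\le L\}$ on which its metric is within $1/L$ of $g_Z$ in the $C^L$ norm, then its metric is not immortal.}

Suppose not. Then for every large $Z$ the metric $g_Z$ is a pointed smooth limit of immortal metrics on closed manifolds. By Claim 1, so is $g_Z'$. Hence there are closed manifolds $N_Z$, containing $\{x\le2Z,\ z\le5Z\}$, with immortal metrics $h_Z$ that are within $1/Z$ of $g_Z'$ on this set, in the $C^Z$ norm of $g_Z'$. Let $h_Z(t)$ be their flows under (\ref{RF}). The conclusions of Claim 7 hold with $h_Z$ in place of $g_Z'$.

By the last assertion of Claim 7 and by Claim 1, the curvature of $h_Z(t)$ on $\partial\Omega_Z\times[0,T+1]$ cannot tend to infinity along any subsequence. So $R\le C_1$ there for all large $Z$. Also $R\ge-n/(2t)$ on $N_Z$, as for every Ricci flow on a closed manifold. Take $t_0$, $\ell$ and $U$ from Claim 11, with $\ell$ so small that
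$$2n\ell^2\le1,\qquad \max(C_1,\,n/T)\le\frac1{8\ell^2}.$$
By Claims 7 and 1, along a subsequence $h_Z(t_0)$ converges smoothly to $g(t_0)$ on compact subsets of $X$. So for large $Z$ the map $U$, extended by $o$ to $N_Z$, satisfies all the hypotheses of Claim 2 with $\Omega=\Omega_Z$. But $\Omega_Z\cong D^3\times S^p$, and $U$ has degree $\pm1$ on $(D^3,\partial D^3)\times\{{\rm point}\}$. This contradicts Claim 2, so $(*)$ holds.

With these $Z$ and $L$, let $r_0=4L+1$. The set $\{x,z\le2L\}$ lies in a hyperbolic ball of radius $r_0$. So the path of Claim 3 can be placed in $N$, and we let $h$ be its endpoint. Then (i) holds by Claim 3 and (ii) holds by $(*)$. The proof of the Theorem is complete.
\vspace{.3in}

The first corollary shows that for our metrics the volume-normalized flow does not converge to any Einstein metric, stable or not, even along a subsequence.

{\bf Corollary 1.} {\it Let $h(t)$, $0\le t<T$, be the maximal solution of (\ref{RF}) starting at a metric as in part (ii) of the Theorem. There are no times $t_j\to T$, constants $c_j>0$ and diffeomorphisms $\varphi_j$ of $N$ such that $c_j\varphi_j^*h(t_j)$ converges smoothly to a metric on $N$.}

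{\bf Proof.} Since $T$ is finite, $\max|\Rm|\to\infty$ as $t\to T$ \cite{H}. Convergence would therefore force $c_j\to\infty$. The scalar curvature of $h(t)$ is bounded below, so the limit would have $R\ge0$. By Gromov and Lawson \cite{GL}, on a closed manifold admitting a metric of nonpositive sectional curvature, every metric with $R\ge0$ is flat. But $\pi_1N$ has exponential growth, so $N$ has no flat metric.

{\bf Corollary 2.} {\it For every $n\ge5$ and $\epsilon>0$, every closed hyperbolic $n$-manifold has a finite cover with an $\epsilon$-pinched metric along whose Ricci flow the largest Ricci eigenvalue is unbounded above. In particular, no pinching constant depending only on $n$ keeps the sectional curvature, or the Ricci curvature, negative.}

{\bf Proof.} Take the metric $h$ of the Theorem. An upper bound for $\Ric$, together with the lower bound for $R$, would bound $|\Ric|$. By \v Se\v sum's theorem \cite{Se}, a Ricci flow on a closed manifold with bounded Ricci curvature cannot become singular in finite time.

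{\bf Remark.} The hypothesis $n\ge5$ is used twice: it gives the weight in Claim 4, and it makes the sphere $S^{n-3}$ positively curved. The proof does not identify the first singularity on $N$, which may occur before the neck of the model has pinched.

\end{document}
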